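\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\catB}{\mathscr{B}}
\newcommand{\catG}{\mathscr{G}}
\newcommand{\catH}{\mathscr{H}}
\newcommand{\catK}{\mathscr{K}}
\newcommand{\catQ}{\mathscr{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
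\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[Splendid equivalences and the sphere spectrum]{Splendid equivalences are Morita equivalences over the sphere spectrum}
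\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C20, 20J06, 55P42, 55P91, 55S10}
\keywords{Splendid Rickard equivalence, block, endotrivial complex, Segal conjecture, Steenrod algebra}

\begin{abstract}
We prove that two blocks of finite groups over a finite field are splendidly Rickard equivalent if and only if the corresponding blocks over the spherical Witt vectors are Morita equivalent. Consequently, the defect group and the fusion system are Morita invariants of a spherical block, and the splendid form of Brou\'e's conjecture is equivalent to a statement about ring spectra. The main ingredient is that finiteness of a group action on a finite $p$-complete spectrum is detected on cyclic subgroups. We also show that every integral endotrivial complex comes from an action on a sphere spectrum, which answers a question of G\'omez and Miller.
\end{abstract}

\maketitle

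\section*{Introduction}

Let $G$ be a finite group and $k$ a finite field of characteristic $p$, and let $\catK(G;k)$ be the bounded homotopy category of $p$-permutation $kG$-modules. Its invertible objects are the \emph{endotrivial complexes} of Miller \cite{Mil24}. G\'omez and Miller \cite{GM26} classified them over every commutative Noetherian ring. Over $\bbZ$ they found endotrivial complexes which come from no invertible genuine $G$-spectrum, and they asked whether these have any origin outside the theory of permutation modules.

The same question can be asked on a much larger scale. Endotrivial complexes give the simplest examples of \emph{splendid Rickard equivalences} \cite{Ric96}, the derived equivalences of blocks given by complexes of $p$-permutation bimodules. These are the equivalences expected in Brou\'e's abelian defect group conjecture \cite{Bro90}, and they preserve the local structure of a block \cite{Pui99}. Yet splendidness is a condition on the terms of a complex, and it refers to the groups rather than to the block algebras.

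In this paper, we show that it becomes a property of the algebras once the coefficients are the sphere spectrum. Let $\bbS$ denote the spherical Witt vectors of $k$; for $k=\bbF_p$ this is the $p$-complete sphere. Each block $b$ of $kG$ determines a direct factor $\bbS[G]b$ of the ring spectrum $\bbS[G]$.

\begin{customthm}{A}[Theorem \ref{thm:main}]
Let $b$ and $c$ be blocks of $kG$ and $kH$, and let $C$ be a complex of $(kGb,kHc)$-bimodules. The following are equivalent.
\begin{enumerate}
\item $C$ is isomorphic in the derived category to a splendid Rickard complex.
\item $C\simeq k\otimes_\bbS M$ for an invertible $(\bbS[G]b,\bbS[H]c)$-bimodule $M$.
\end{enumerate}
In particular, $kGb$ and $kHc$ are splendidly Rickard equivalent if and only if the $\bbS$-algebras $\bbS[G]b$ and $\bbS[H]c$ are Morita equivalent.
\end{customthm}

Nothing is assumed about $M$ beyond invertibility. The permutation modules, and with them a correspondence between the $p$-subgroups of $G$ and $H$, are produced by the proof.

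\begin{customthm}{B}[Corollary \ref{cor:blocks}]
Assume $k$ is a splitting field for all subgroups of the groups involved.
\begin{enumerate}
\item The Morita equivalence class of the $\bbS$-algebra $\bbS[G]b$ determines the defect group and the fusion system of $b$.
\item The splendid form of Brou\'e's conjecture holds for a block with abelian defect group if and only if the block is Morita equivalent over $\bbS$ to its Brauer correspondent.
\end{enumerate}
\end{customthm}

The implication (b)$\Rightarrow$(a) of Theorem A is the main result. Its closest classical relatives are the rigidity theorems of Roggenkamp--Scott \cite{RS87} and Weiss \cite{Wei88} for $p$-groups over $\bbZ_p$. Brou\'e's conjecture over ring spectra has been considered by Treumann \cite{Tre15} and by Feng--Treumann--Yuan \cite{FTY}. To our knowledge, that work concerns lifting particular equivalences, that is, cases of (a)$\Rightarrow$(b). We now describe the two directions.

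\subsection*{Lifting to the sphere}
Call an action of $G$ on a finite $\bbS$-module \emph{genuine} if it lies in the thick subcategory generated by the objects $\bbS[X]$, for finite $G$-sets $X$. By the Segal conjecture, a genuine object $M$ has a \emph{weight complex} $w(M)\in\catK(G;k)$. In \S\ref{sec:lifting} we extend Rickard's lifting argument \cite[\S5]{Ric96} from the Witt vectors to the sphere. This gives (a)$\Rightarrow$(b), and it also answers the question of \cite{GM26}.

\begin{customthm}{C}[Corollary \ref{cor:endotrivial}]
Let $x\in\Pic(\catK(G;\bbZ))$. There is an action of $G$ on a sphere spectrum $L\simeq S^n$ such that, for every prime $p$, the completion $L^\wedge_p$ is genuine with weight complex $\bbF_p\otimes x$.
\end{customthm}

A closely related classification of homotopy actions on spheres by dimension functions was announced by Grodal and Smith; see the discussion in \cite{OY18}.

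\subsection*{Detection on cyclic subgroups}
Not every action is genuine. For instance, a representation sphere can be raised to a $p$-adic power, and its fixed points then have $p$-adic dimension. We show in \S\ref{sec:steenrod} and \S\ref{sec:detection} that every failure is visible on a cyclic subgroup.

\begin{customthm}{D}[Theorem \ref{thm:detection}]
An action of $G$ on a finite $\bbS$-module is genuine if and only if its restriction to every cyclic $p$-subgroup is genuine.
\end{customthm}

The reduction to elementary abelian groups follows Carlsson's proof of the Segal conjecture \cite{Car84}. For these groups we study localized equivariant cohomology as a module over the Steenrod algebra, as in \cite{AGM85,DW88}. Our modules need not be unstable. The substitute for instability is a Frobenius descent argument modeled on Gieseker's theory of stratified bundles \cite{Gie75}.

\subsection*{Untwisting a bimodule}
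In \S\ref{sec:cyclic} we determine what can happen over a cyclic group. In \S\ref{sec:blocks} we deduce that an invertible bimodule has $p$-adic dimensions on the cyclic subgroups of a defect group, well defined modulo $\bbZ$ and stable under fusion. We cancel them with a $p$-adic representation sphere and apply Theorem D. This step is modeled on the twisting of source algebras by stable endopermutation modules; see \cite{Lin18}. The paper ends with some open questions.

\subsection*{Conventions}
All groups are finite.
\begin{enumerate}
\item Bimodules for $G$ and $H$ are regarded as objects with an action of $G\times H$.
\item A \emph{splendid Rickard complex} is a bounded complex $C$ of $p$-permutation $(kGb,kHc)$-bimodules, projective on each side, with homotopy equivalences $C\otimes_{kH}C^*\simeq kGb$ and $C^*\otimes_{kG}C\simeq kHc$. The projectivity condition says that all vertices are twisted diagonal.
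\item We write $\bbW=\pi_0\bbS$ for the Witt vectors of $k$, and $\ol M=k\otimes_\bbS M$.
\end{enumerate}

\section{Borel-equivariant preliminaries}\label{sec:prelim}

\begin{notation}
Set $\catB(G)=\Fun(BG,\Perf(\bbS))$. This is a rigid symmetric monoidal stable $\infty$-category with mapping spectra $(M^*\otimes N)^{hG}$. Let $\catH(G)$ consist of the summands of the objects $\bbS[X]$, for finite $G$-sets $X$. Let $\catG(G)$ be the thick subcategory they generate; its objects are called \emph{genuine}. For $H\leq G$, we call $M$ \emph{$H$-perfect} if it is a perfect $\bbS[H]$-module.
\end{notation}

\begin{recollection}\label{rec:basic}
A map in $\catB(G)$ is an equivalence if its reduction to $k$ is. Likewise $M$ is $H$-perfect if $\ol M$ is perfect over $kH$. Every $M$ is a retract of $\Ind_S^G\Res^G_SM$ for a Sylow $p$-subgroup $S$. It is also a retract of $\bbS\otimes_{S^\wedge_p}M$, since $\bbS$ is finite \'etale over $S^\wedge_p$. So to prove that an object is genuine, we may assume that $G$ is a $p$-group and $k=\bbF_p$.
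\end{recollection}

\begin{notation}
Let $P$ be a $p$-group and $M\in\catB(P)$. Let $\beta M=F(EP_+,M)$ be the associated Borel complete genuine $P$-spectrum. For $R\leq P$, let $\Phi^RM$ be the spectrum with $N_P(R)/R$-action underlying the geometric fixed points $\Phi^R\beta M$.

Let $W=W_P$ be the sum of one complex linear character with kernel $R$ for each maximal subgroup $R<P$, and let $a\colon S^0\to S^W$ be the Euler map. Then
\[
\Phi^PM=\colim_n\,(S^{nW}\otimes M)^{hP}.
\]
For $P$ of order $p$, this is the Tate construction $M^{tP}$.
\end{notation}

\begin{recollection}\label{rec:segal}
Carlsson's theorem \cite{Car84} says that for a $p$-group, the Borel completion of a finite genuine spectrum is a $p$-adic equivalence. It has the following consequences.
\begin{enumerate}
\item For any $G$ and any finite $G$-set $X$, the spectrum $\bbS[X]^{hG}$ is connective, its homotopy groups are finitely generated over $\bbZ_p$, and $\pi_0\bbS[X]^{hG}\to k[X]^G$ is surjective.
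\item If $M\in\catG(P)$, then $\Phi^R\beta M$ is Borel complete. The functor $\Phi^R$ is symmetric monoidal from $\catG(P)$ to $\catG(N_P(R)/R)$, and $\Phi^R\bbS[X]=\bbS[X^R]$. The map $\pi_0\bbS[X]^{hP}\to\bbW[X^R]$ lifts the Brauer homomorphism $\Br_R$.
\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec:NS}
Let $Q\neq1$ be a cyclic $p$-group and $Z\leq Q$ its subgroup of order $p$. For bounded below $M$, one has $M^{tQ}\simeq(M^{tZ})^{hQ/Z}$ by \cite[Lemma II.4.1]{NS18}. Thus $\Phi^Z\beta M$ is Borel complete, and $\Phi^QM\simeq\Phi^{Q/Z}(M^{tZ})$.
\end{recollection}

\begin{lemma}\label{lem:euler}
Let $P$ be a $p$-group and $M\in\catB(P\times H)$. Suppose that $a^n\colon S^{-nW}\otimes M\to M$ factors through an object $F$, possibly zero. Then $M$ lies in the thick subcategory generated by $F$ and the objects $\Ind\Res_{R\times H}M$ for $R<P$.
\end{lemma}
\begin{proof}
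The unit sphere of $nW$ has proper isotropy, so the cofiber of $a^n$ lies in this subcategory. In the Verdier quotient, $a^n$ is therefore both invertible and zero.
\end{proof}

\begin{construction}[$p$-adic spheres]\label{cons:spheres}
Let $\tilde R(P)$ be the group of virtual complex representations of dimension zero. The infinite loop space $BSL_1(S^\wedge_p)$ has finite $p$-groups as homotopy groups, so $[BP,BSL_1(S_p^\wedge)]$ is a $\bbZ_p$-module. Hence $\chi\mapsto S^\chi$ extends to a homomorphism
\[
J\colon\bbZ_p\otimes\tilde R(P)\to\Pic(\catB(P)),
\]
natural in $P$. Note that $\ol{J(\chi)}\simeq k$. Set $d_\chi(R)=\dim\chi^R\in\bbZ_p$.

Let $Q$ be cyclic. Linear characters with the same kernel have $p$-adically equivalent spheres, by a power map. Choosing one character for each kernel, we see that $J(\chi)$ depends only on $d_\chi$. We also see that every $\bbZ_p$-valued function $d$ on the subgroups of $Q$ with $d(1)=0$ occurs. We write $L(d)$ for the resulting object. If $d$ is $\bbZ$-valued, then $L(d)$ is a virtual representation sphere, hence genuine. For $Q$ of order $p$, we write $L_\gamma=L(d)$ where $\gamma=d(Q)$.
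\end{construction}

\section{Lifting complexes of permutation modules}\label{sec:lifting}

\begin{construction}[Weight complexes]\label{cons:weight}
By Recollection \ref{rec:segal}(a), reduction to $k$ is a full functor from the homotopy category of $\catH(G)$ to $p$-permutation $kG$-modules. Let $\calJ$ be its kernel. If $f\in\calJ$ is an endomorphism, then $1-f$ is invertible. So $\calJ$ lies in the radical, and each endomorphism ring is finite over $\bbZ_p$. It follows that idempotents lift, and that reduction is bijective on isomorphism classes.

The mapping spectra of $\catH(G)$ are connective. Therefore, exact functors out of $\catG(G)$ are equivalent to additive functors out of $\catH(G)$; see \cite{Bon10,Sos19}. In particular, reduction extends to an exact functor
\[
w\colon\catG(G)\to\catK(G;k),
\]
and $w(M)\simeq\ol M$ in the derived category. By the same universal property, $w$ commutes with any exact operation which commutes with reduction on $\catH$.
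\end{construction}

\begin{theorem}\label{thm:lifting}
Let $C$ be a bounded complex of $p$-permutation $k[G\times H]$-modules which are projective over $kH$. Suppose that the complex of $kG$-modules $\Hom_{kH}(C,C)$ is homotopy equivalent to a module in degree $0$. Then $C\simeq w(M)$ for some $M\in\catG(G\times H)$.
\end{theorem}
\begin{proof}
Let $T$ be the sum of the objects $\bbS[(G\times H)/R]$, over the $p$-subgroups $R$ with $R\cap H=1$. Put $\calE=\End(T)$ and $\ol\calE=\End_{k[G\times H]}(\ol T)$. Then $C$ is a perfect $\ol\calE$-module, and we must lift it to a perfect $\calE$-module.

Let $X$ and $Y$ be summands of finite sums of copies of $T$. Then $\Hom_H(X,Y)$ lies in $\catH(G)$ and reduces to $\Hom_{kH}(\ol X,\ol Y)$. Moreover,
\[
\pi_j\Map(X,Y)=N_j(\Hom_H(X,Y)),\qquad\text{where }N_j(U)=\pi_j(U^{hG}).
\]
Let $\calJ^nN_j(U)$ be the sum of the images of $N_j(f)$, where $f$ runs over the composites of $n$ maps in $\calJ$ with target $U$. This filtration is equivalent to the $p$-adic one. The quotient $N_{j,n}=\calJ^nN_j/\calJ^{n+1}N_j$ annihilates $\calJ$, so it is an additive functor on $p$-permutation $kG$-modules.

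We obtain a complete filtration of $\pi_j\calE$ by sub-bimodules. If a map of $T$ reduces to zero, then composition with it on either side is an endomorphism of $\Hom_H(T,T)$ lying in $\calJ$. So the layers
\[
I_{j,n}=N_{j,n}(\Hom_{kH}(\ol T,\ol T))
\]
are $\ol\calE$-bimodules, and $I_{0,0}=\ol\calE$. Refining the Postnikov tower accordingly, we reach $\calE$ from $\ol\calE$ by square-zero extensions of connective $\mathbb{E}_1$-rings, with kernels $\Sigma^jI_{j,n}$, and by inverse limits; see \cite[\S7.4.1]{HA}.

The obstruction to lifting a perfect module along one of these extensions lies in
\[
\pi_{-j-2}\Map_{\ol\calE}(C,C\otimes_{\ol\calE}I_{j,n})
=H_{-j-2}\big(N_{j,n}(\Hom_{kH}(C,C))\big);
\]
see \cite[\S16.2]{SAG}. This group is zero, because additive functors preserve homotopy equivalences. Finally, a finite filtration with projective quotients lifts along each extension. Choosing such filtrations compatibly shows that a compatible system of lifts has a perfect inverse limit, which is again a lift.
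\end{proof}

\begin{corollary}\label{cor:endotrivial}
Every endotrivial complex over $k$ is the weight complex of an invertible genuine object. For $x\in\Pic(\catK(G;\bbZ))$, there is an action of $G$ on a sphere spectrum $L$ such that, for all $p$, the completion $L^\wedge_p$ is genuine and $w(L^\wedge_p)\simeq\bbF_p\otimes x$.
\end{corollary}
\begin{proof}
The first claim is the case $H=1$ of Theorem \ref{thm:lifting}. The lift is invertible because its reduction is.

The homology of $x$ is a copy of $\bbZ$ in a single degree $n$, on which $G$ acts by a character $\omega\colon G\to\{\pm1\}$; see \cite[\S3]{GM26}. For each $p$, let $L^{(p)}$ be a lift of $\bbF_p\otimes x$, and let $\omega_p\colon G\to\bbZ_p^\times$ be the action on $\pi_nL^{(p)}$. We claim that $\omega_p=\omega$. For odd $p$, this holds because the two characters have finite order and agree modulo $p$. For $p=2$, both take values in $\{\pm1\}$, so it suffices to consider $g$ of $2$-power order. The Lefschetz numbers $(-1)^n\omega(g)$ and $(-1)^n\omega_2(g)$ both equal the Euler characteristic of the Brauer construction of $\bbF_2\otimes x$ at $\langle g\rangle$. Indeed, these identities are additive and hold for permutation objects.

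Let $\sigma$ be the real line with character $\omega$. The objects $S^{1-n-\sigma}\otimes L^{(p)}$ now define a map from $BG$ to $\prod_pBSL_1(S_p^\wedge)\simeq BSL_1(S)$. Tensoring the resulting action with $S^{n-1+\sigma}$ gives $L$.
\end{proof}

\section{Modules over the Steenrod algebra}\label{sec:steenrod}

In this section $V$ is an elementary abelian $p$-group of rank $r$, and cohomology has coefficients in $\bbF_p$.

\begin{notation}
Let $\calO=\bbF_p[y_1,\dots,y_r]\subseteq H^*(V)$ be the subring generated by Chern classes. Let $\zeta$ be the Euler class of $W_V$, which is the product of one linear form for each hyperplane. The subscript ``$\loc$'' means that $\zeta$ is inverted.

Let $\calA$ be the Steenrod algebra, and let $\calP$ be its quotient by the Milnor primitives $Q_j$. Thus $\calP$ is the algebra of reduced powers, with $P^i=Sq^{2i}$ for $p=2$. A \emph{$V$-module} is a finitely generated graded $H^*(V)$-module with an action of $\calA$ satisfying the Cartan formula. For $R\leq V$, let $\frakp_R$ be the kernel of $H^*(V)\to H^*(R)$.

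For a complex representation $\alpha$, let $\calM(\alpha)$ be the twist of $\calM$ by the Thom class of $-\alpha$, which has degree $-2\dim\alpha$. For $c\in\bbZ_p$, let $\calT_c$ be the free $H^*(V)$-module on a class of degree $0$ which is killed by the $Q_j$, and on which $\calP$ acts as it does on $\zeta^c$. This makes sense because each operation depends only on $c$ modulo a power of $p$. A \emph{Thom module} is a shift of some $\calT_c$. It is \emph{integral} if $c\in\bbZ$.
\end{notation}

\begin{recollection}\label{rec:serre}
By Serre \cite{Ser65}, the homogeneous primes of $\calO$ stable under $\calP$ are generated by linear forms. Hence the support of a $V$-module is a union of subspaces defined over $\bbF_p$. Likewise, a finitely generated graded $\calO_\loc$-module with a compatible action of $\calP$ or $\calA$ is torsion-free.
\end{recollection}

\subsection{Thom submodules}

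\begin{lemma}\label{lem:even}
Let $\calM$ be a $V$-module with $\calM_\loc\neq0$. Then $\calM_\loc$ contains a nonzero $\calO_\loc$-submodule $\calN$ which is killed by the $Q_j$, stable under $\calP$, and simple as a graded $\calO_\loc$-module with $\calP$-action. The map $H^*(V)\otimes_\calO\calN\to\calM_\loc$ is injective. In particular, $H^*(V)_\loc$ is simple.
\end{lemma}
\begin{proof}
The $Q_j$ are anticommuting $\calO$-linear operators of square zero on a torsion-free module of finite rank. So their common kernel is nonzero, and $\calA$ acts on it through $\calP$. Take for $\calN$ a nonzero stable submodule of minimal rank; it is simple by Recollection \ref{rec:serre}.

Let $u_i\in H^1(V)$ have Bockstein $y_i$. The matrix $(Q_ju_i)=(y_i^{p^j})$, for $0\leq j<r$, has determinant a unit times $\zeta$. So there are $\calO_\loc$-linear combinations $\partial_i$ of the $Q_j$ with $\partial_iu_l=\delta_{il}$. Since $H^*(V)$ is free over $\calO$ on the square-free monomials in the $u_i$, applying the $\partial_i$ proves injectivity. It also shows that the common kernel in $H^*(V)_\loc$ is $\calO_\loc$, which is simple by Recollection \ref{rec:serre}.
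\end{proof}

\begin{definition}
A $V$-module $\calM$ is \emph{integral at $R\leq V$} if the localization of the $R$-module $\calM/\frakp_R\calM$ has a finite filtration whose quotients are shifts of $H^*(R)_\loc$. It is \emph{integral} if this holds for all $R$.
\end{definition}

Every module is integral at the trivial subgroup. The $V$-modules $H^*(R)$ and their twists by virtual representations are integral.

\begin{lemma}\label{lem:closure}
Integrality at $R$ passes to extensions, quotients and submodules.
\end{lemma}
\begin{proof}
Extensions and quotients follow from right exactness and the simplicity of $H^*(R)_\loc$. Write $V=R\times R'$ and filter $\calM$ by the submodules $\calM^i=H^{\geq i}(R')\calM$. Each layer is a quotient of $H^i(R')\otimes\calM/\frakp_R\calM$, with trivial action on the first factor. If $\calM'\subseteq\calM$, then by Artin--Rees $\calM'/\frakp_R\calM'$ is a subquotient of $\calM/\calM^i$ for large $i$.
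\end{proof}

\begin{proposition}\label{prop:thom}
Let $\calM$ be a $V$-module which is integral at every proper subgroup, with $\calM_\loc\neq0$. Then $\calM$ contains a Thom module. If $r\geq2$, this Thom module is integral.
\end{proposition}
\begin{proof}
The case $r=0$ is clear. Take $\calN$ as in Lemma \ref{lem:even}. After a shift it lies in even degrees, and in this proof we halve all degrees.

\emph{Step 1: Frobenius descent.} Let $\calP_h\subseteq\calP$ be the normal sub-Hopf algebra dual to $\bbF_p[\xi_1,\xi_2,\dots]/(\xi_i^{p^h})$, and let $\calN_h$ be the module of $\calP_h$-invariants in $\calN$. We claim that
\[
\calN=\calO_\loc\otimes_{\calO_\loc^{p^h}}\calN_h,
\]
and that the degrees of $\calN_h$ lie in a single class $\gamma_h$ modulo $p^h$.

The algebra $\calP_1$ is generated by commuting primitives $D_1,D_2,\dots$ with $D_t^p=0$ and $D_t(y)=y^{p^t}$ for linear $y$. The operators $D_1,\dots,D_r$ form a basis for the derivations of $\calO_\loc$. They define an integrable connection on $\calN$ with vanishing $p$-curvature.

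For $t>r$, we have $D_t=\sum_{i\leq r}c_{t,i}D_i$ on $\calO$, where the $c_{t,i}$ are $p$-th powers of Dickson polynomials. On $\calN$, the differences $D_t-\sum c_{t,i}D_i$ are $\calO$-linear, nilpotent, and commute with all the $D_i$. Their common kernel is therefore nonzero and stable under the connection. By Cartier's theorem \cite[Theorem 5.1]{Kat70}, we get $\calN_1\neq0$, and $\calO_\loc\otimes\calN_1\to\calN$ is injective.

Now $\calP$ acts on $\calN_1$ through $\calP/\!/\calP_1$, which is a copy of $\calP$ with degrees multiplied by $p$. So each degree class of $\calN_1$ modulo $p$ generates a stable submodule of $\calN$. Simplicity gives the claim for $h=1$, and shows that $\calN_1$ is simple over $\calO^p_\loc$. The claim follows by iteration. Since $\calN_{h+1}\subseteq\calN_h$, the $\gamma_h$ converge to some $\gamma\in\bbZ_p$. We take each $\gamma_h$ to be a non-negative integer.

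\emph{Step 2: weights along a hyperplane.} Let $\calL$ be the intersection of $\calN$ with the image of $\calM$. This is a finitely generated $\calO$-lattice stable under $\calP$. Fix a hyperplane $R$, with equation $y=y_1$. The $V$-module $H^*(V)\otimes_\calO\calL$ is a subquotient of $\calM$, so it is integral at $R$. By Lemma \ref{lem:even} for $R$, the localization of $\calL/y\calL$ is then filtered by free modules of rank one on $\calP$-invariant generators. Let $n_1,n_2,\dots$ be their degrees. Choose $N$ with $|n_j|\leq N$ for all $j$ and all hyperplanes, and let $p^h>2N$.

Consider the substitution
\[
\sigma\colon\quad y_1\mapsto(1+\epsilon_1)y_1,\qquad y_j\mapsto y_j+\epsilon_j\quad(j\geq2),
\]
where $\epsilon_j^{p^h}=0$. By Step 1, it extends to $\calN$ by acting trivially on $\calN_h$. Solving a linear system with matrix $(y_j^{p^i})$, we find $\xi_0,\dots,\xi_{r-1}$, linear in the $\epsilon_j$ with coefficients in the local ring $\calO_{(y)}$, such that
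\[
\sigma(z)=z+\sum_i\xi_iz^{p^i}\quad\text{for all linear $z$.}
\]
The equation for $y_1$ gives $\xi_0\equiv\epsilon_1$ modulo $y$. In terms of the Milnor basis $P^I$, every homogeneous $m\in\calN$ satisfies
\[
\sigma(m)=\sum_{I=(i_1,\dots,i_{r-1})}(1+\xi_0)^{\deg m-\gamma-\sum i_j}\,\xi^IP^I(m).
\]
Indeed, both sides are $\sigma$-semilinear and fix $\calN_h$.

So $\sigma$ preserves $\calL_{(y)}$. Setting $\epsilon_j=0$ for $j\geq2$, the action of $1+\epsilon_1$ grades $\calL_{(y)}$ by weights in $\bbZ/p^h$. The formula shows that the weights on $\calL_{(y)}/y$ are the numbers $n_j-\gamma$. Hence the lattice $\calL'=\zeta^{\gamma_h+N}\calL_{(y)}$ is stable under $\sigma$, and the weights on $\calL'/y$ are represented by integers in $[0,2N]$.

\emph{Step 3: a bound on poles.} Fix a nonzero homogeneous $m\in\calL$, independent of $h$, and write
\[
\zeta^{\gamma_h+N}m=\sum_{0\leq i_1,\dots,i_r<p^h}y_1^{i_1}\cdots y_r^{i_r}\,m_I,\qquad m_I\in\calN_h.
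\]
Stability under $\sigma$ and Taylor's formula give $y^{i_1}m_I\in\calL'$ for every $I$. If $m_I\neq0$, write $y^{i_1}m_I=y^em'$ with $e\geq0$ and $m'\in\calL'\setminus y\calL'$. Then $m'$ has weight $i_1-e<p^h$. This weight is congruent to an integer in $[0,2N]$, so $i_1-e\leq2N$. Thus $m_I\in y^{-2N}\calL'$.

The $\calO^{p^h}$-module spanned by the $m_I$ is independent of the linear coordinates. So this bound holds along every hyperplane. Let $\calL^{**}$ be the reflexive hull of $\calL$. For a nonzero $m_I$, we conclude that $\zeta^{-\gamma_h}m_I$ lies in $\zeta^{-N}\calL^{**}$ and has degree at most $\deg m+N\deg\zeta$.

There are only finitely many such elements. So a single $m_\infty\neq0$ satisfies $\zeta^{\gamma_h}m_\infty\in\calN_h$ for infinitely many $h$. Hence $\calP$ acts on $m_\infty$ as it does on $\zeta^{-\gamma}$. For large $n$, the submodule $\zeta^n\calM$ embeds in $\calM_\loc$, and it contains $\zeta^{n'}m_\infty$ for large $n'$. This element generates a shift of $\calT_c$, with $c=n'-\gamma$.

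\emph{Step 4: integrality.} Let $r\geq2$ and let $R$ have order $p$. Exactly $p^{r-1}$ hyperplanes do not contain $R$. So $\calT_c/\frakp_R\calT_c$ is the Thom module for $R$ with exponent $cp^{r-1}$. By Lemma \ref{lem:closure}, its localization contains a nonzero $\calA$-invariant element. This forces $cp^{r-1}\in\bbZ$, and hence $c\in\bbZ$.
\end{proof}

\begin{corollary}\label{cor:filtration}
Let $\calM$ be integral at every proper subgroup, which is automatic for $r=1$. Then $\calM$ has a finite filtration whose quotients are Thom modules, except for a last quotient with zero localization. If $r\geq2$, then $\calM$ and all these quotients are integral.
\end{corollary}
\begin{proof}
Induct on the rank of $\calM_\loc$, using Proposition \ref{prop:thom} and Lemma \ref{lem:closure}.
\end{proof}

\subsection{Vanishing of Ext groups}

Set
\[
\kappa(\calM)=\inf\{\,t-s\mid\Ext_\calA^s(\bbF_p,\Sigma^t\calM)\neq0\,\}.
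\]
For an extension, $\kappa$ is at least the minimum of its values on the two ends.

\begin{recollection}\label{rec:AGM}
We use two results of Adams--Gunawardena--Miller \cite{AGM85}. First, $\Ext_\calA(\bbF_p,H^*(V))$ is the sum of the groups $\Ext_\calA(H^*(V/R),\bbF_p)$ for $R\leq V$. In particular, $\kappa(H^*(V))\geq0$.

Second, let $\calA(h)$ be the subalgebra generated by the Bockstein and the $P^{p^j}$ with $j<h$. Let $\hat H$ be the Tate cohomology of $C_p$. The Singer construction $\mathsf R(N)=\hat H\otimes N$ is an exact functor from $\calA(h-1)$-modules to $\calA(h)$-modules with a compatible $\hat H$-action. It is compatible with increasing $h$, and $\mathsf R(\bbF_p)=\hat H$. The $\calA(h)$-module $\mathsf R(\calA(h-1))$ is free on generators of degrees congruent to $-1$ modulo $2p^h$. See \cite[\S2]{AGM85} and \cite[\S3]{LNR12}. (The version for $C_p$ is a sum of $p-1$ copies of the version for $\Sigma_p$, translated by powers of $y^{p^h}$.)
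\end{recollection}

\begin{lemma}\label{lem:kappa}
\leavevmode
\begin{enumerate}
\item For a representation $\alpha$ of $V$, one has $\kappa(H^*(V)(\alpha))\geq2\dim\alpha^V$.
\item If $r=1$ and $c\notin\bbZ$, then $\kappa(\calT_c)\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), induct on $r$ and $\dim\alpha$. The case $\alpha=0$ is Recollection \ref{rec:AGM}, and trivial summands only shift degrees. Suppose $\alpha=\alpha'\oplus\lambda$, where $\lambda$ is a nontrivial character with kernel $R$. The Euler class of $\lambda$ gives an injection $H^*(V)(\alpha')\to H^*(V)(\alpha)$. Its cokernel is an extension of two copies of $H^*(R)(\alpha)$, one of them shifted up by one. Since $\dim\alpha^R>\dim\alpha^V$, the claim follows.

For (b), write $\hat H_c=(\calT_c)_\loc$ and $\mathsf R_c(N)=\hat H_c\otimes_{\hat H}\mathsf R(N)$. Over $\calA(h)$, the module $\mathsf R_c(N)$ is a shift of $\mathsf R(N)$ by $-2c_h$, for any integer $c_h\equiv c$ modulo $p^h$. So $\mathsf R_c(\calA(h-1))$ is free on generators of degrees congruent to $-1-2c$ modulo $2p^h$. No integer satisfies this congruence for all $h$. Therefore
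\[
\Tor^\calA(\bbF_p,\mathsf R_c(\calA))=\colim_h\Tor^{\calA(h)}\big(\bbF_p,\mathsf R_c(\calA(h-1))\big)=0.
\]
Applying $\mathsf R_c$ to a free resolution of $\bbF_p$ gives $\Tor^\calA(\bbF_p,\hat H_c)=0$. The dual of $\hat H_c$ is a shift of $\hat H_{-c}$, so also $\Ext_\calA(\bbF_p,\hat H_c)=0$. Finally, $\hat H_c/\calT_c$ lies in negative degrees, so $\kappa(\hat H_c/\calT_c)\geq1$. The long exact sequence gives the result.
\end{proof}

\begin{definition}
A $V$-module $\calM$ is \emph{negligible} if $\kappa(\calM(nW))\to\infty$ as $n\to\infty$.
\end{definition}

\begin{lemma}\label{lem:negligible}
A $V$-module $\calM$ is negligible in each of the following cases.
\begin{enumerate}
\item $r=1$ and $\calM$ is a Thom module which is not integral.
\item $\calM_\loc=0$, and either $\calM$ is integral or $r\leq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), $\calT_c(nW)$ is $\calT_{c-n}$ with its generator moved to degree $-2n$, so Lemma \ref{lem:kappa}(b) applies.

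In case (b), a product of ideals $\frakp_R$ with $R<V$ annihilates $\calM$. So $\calM$ is filtered by modules for proper subgroups. By Corollary \ref{cor:filtration} and induction on the rank, it is filtered by Thom modules for proper subgroups $R$. These are integral, except possibly when $R$ has order $p$.

The restriction of $W$ to $R$ contains a trivial character, and it contains a character with each hyperplane of $R$ as kernel. Twisting by a character depends only on its kernel. So for large $n$, the twist of an integral Thom module by $nW$ is a fixed shift of $H^*(R)(\alpha)$, for a representation $\alpha$ with $\dim\alpha^R\geq n$. Lemma \ref{lem:kappa}(a) applies to it. The non-integral Thom modules are handled as in case (a).
\end{proof}

\section{Detection on cyclic subgroups}\label{sec:detection}

By Recollection \ref{rec:basic}, we may take $k=\bbF_p$ in this section.

\begin{recollection}\label{rec:adams}
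For a tower of bounded below $p$-complete spectra $Y_n$ of finite type, there is a strongly convergent Adams spectral sequence from $\Ext_\calA(\colim H^*Y_n,\bbF_p)$ to $\pi_*\lim Y_n$; see \cite{CMP87} and \cite[\S2]{LNR12}.

For $M\in\catB(V)$, let $\sfH(M)=H^*((M^*)_{hV})=H^*(V;\ol M)$. This is a $V$-module, and $\sfH(S^\alpha\otimes M)=\sfH(M)(\alpha)$. Its support is the support variety of $\ol M$. Filtering $EV$ by skeleta gives
\[
\Ext^s_\calA(\bbF_p,\Sigma^t\sfH(M))\Rightarrow\pi_{t-s}M^{hV}.
\]
If $M$ is genuine, then $\sfH(M)$ is integral, by Lemma \ref{lem:closure}.
\end{recollection}

\begin{lemma}\label{lem:cell}
Let $M\in\catB(V)$.
\begin{enumerate}
\item Suppose $\sfH(M)$ has a finite filtration whose quotients are negligible or integral Thom modules for $V$, with at least one of the second kind. Then some map $S^{j-nW}\to M$ is injective on $\sfH(-)_\loc$.
\item If $\sfH(M^*\otimes M)$ is negligible, then $M$ lies in the thick subcategory generated by the objects $\Ind_R^V\Res^V_RM$ for $R<V$.
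\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\calT$ be an integral Thom module. There is an integer $j(\calT)$ such that, for large $n$, the module $\calT(nW)$ contains a nonzero $\calA$-invariant class of degree $-j(\calT)$. Lemma \ref{lem:kappa}(a) gives $\kappa(\calT(nW))\geq j(\calT)$. Let $j$ be the least $j(\calT)$ among the quotients. For large $n$, we have $\kappa(\sfH(M)(nW))\geq j$.

Take the first quotient with $j(\calT)=j$, and let $\calM'$ be the part of the filtration preceding it. Then $\kappa(\calM'(nW))\geq j$. So the obstruction in $\Ext^1$ vanishes, and the invariant class lifts to an invariant class in $\sfH(S^{nW}\otimes M)$. This lift is nonzero after localization.

The differentials on this class land in stem $j-1$, where the spectral sequence vanishes. So the class is realized by a map $S^j\to S^{nW}\otimes M$. The induced map on localizations is injective since $H^*(V)_\loc$ is simple.

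(b) For large $n$, the spectral sequence gives $\pi_0(S^{nW}\otimes M^*\otimes M)^{hV}=0$. So $a^n$ is zero on $M$, and Lemma \ref{lem:euler} applies.
\end{proof}

\begin{proposition}\label{prop:orderp}
Let $Z$ have order $p$.
\begin{enumerate}
\item If $\gamma\notin\bbZ$, then $L_\gamma^{tZ}=0$.
\item The objects $L_\gamma$ and $\bbS[Z]$ generate $\catB(Z)$ as a thick subcategory.
\item For $M\in\catB(Z)$, the spectra $(L_\gamma^{-1}\otimes M)^{tZ}$ are finite $\bbS$-modules. They vanish for all but finitely many classes $\gamma\in\bbZ_p/\bbZ$. If they all vanish, then $M$ is $Z$-perfect.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\sfH(L_\gamma)=\calT_\gamma$, so (a) follows from Lemma \ref{lem:negligible}(a) and the spectral sequence.

If $\sfH(M)_\loc=0$, then $\ol M$ is perfect, and so is $M$. Otherwise, by Proposition \ref{prop:thom}, some $\sfH(L_\gamma^{-1}\otimes M)$ contains an integral Thom module. Corollary \ref{cor:filtration} and Lemma \ref{lem:negligible} verify the hypothesis of Lemma \ref{lem:cell}(a). We obtain a map $S^{j-nW}\otimes L_\gamma\to M$ whose cofiber has localized cohomology of smaller rank. Induction gives (b). This map is nonzero on Tate cohomology, so it defines a nonzero class in $\pi_j(L_\gamma^{-1}\otimes M)^{tZ}$. Together with (a) and (b), this gives (c).
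\end{proof}

\begin{lemma}\label{lem:perfect}
If $M\in\catB(G)$ is perfect over every subgroup of order $p$, then it is $G$-perfect.
\end{lemma}
\begin{proof}
Let $V\leq G$ be elementary abelian. The support variety of $\ol M$ over $V$ is a union of rational subspaces, by Recollection \ref{rec:serre}. By hypothesis it contains no rational line, so it is trivial. Chouinard's theorem now shows that $\ol M$ is perfect over $kG$.
\end{proof}

\begin{proposition}\label{prop:elab}
Let $V$ have rank at least $2$. If $M\in\catB(V)$ is genuine over every proper subgroup, then $M$ is genuine.
\end{proposition}
\begin{proof}
Let $\lambda$ be a nontrivial character with Euler class $y$. The cofiber of $S^{-\lambda}\otimes M\to M$ is built from objects induced from $\ker\lambda$, so it is genuine. Its cohomology contains $\sfH(M)/y\sfH(M)$. Hence $\sfH(M)$ is integral at every proper subgroup, and so it is integral by Corollary \ref{cor:filtration}.

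If $\sfH(M)_\loc\neq0$, then Lemmas \ref{lem:negligible}(b) and \ref{lem:cell}(a) give a map from a genuine object to $M$ whose cofiber has localized cohomology of smaller rank. So we may assume $\sfH(M)_\loc=0$. Then $\sfH(M^*\otimes M)_\loc=0$ by support theory. The first paragraph, applied to $M^*\otimes M$, shows that $\sfH(M^*\otimes M)$ is integral. It is therefore negligible, and Lemma \ref{lem:cell}(b) concludes.
\end{proof}

The next lemma adapts part of Carlsson's argument \cite{Car84}.

\begin{lemma}\label{lem:frattini}
Let $P$ be a $p$-group with Frattini subgroup $K\neq1$, and put $V=P/K$. If $M\in\catB(P)$ is genuine over every proper subgroup, then $\Phi^PM\simeq\Phi^V(\Phi^KM)$.
\end{lemma}
\begin{proof}
Let $X=\beta M$, and let $\calF$ be the family of subgroups not containing $K$. We first show that
\[
F(S^{\infty W},E\calF_+\otimes X)^P=\lim_n\,(S^{-nW}\otimes E\calF_+\otimes X)^P
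\]
vanishes. The isotropy filtration reduces this to the vanishing of
\[
\lim_n\,(S^{-nW^R}\otimes\Phi^RM)_{hN_P(R)/R}
\]
for each $R\in\calF$. Here $\Phi^RM$ is a finite $\bbS$-module, since $R$ is proper.

If $R$ is not normal, then $N_P(R)$ fixes a nonzero vector of $W^R$, so the transition maps are null. If $R$ is normal, then $P/R$ is not elementary abelian. The Euler class of $W^R$ is then nilpotent in $H^*(P/R)$, by Serre's theorem on products of Bocksteins \cite{Ser65}. In both cases the colimit of the cohomology groups is zero, and the limit vanishes by Recollection \ref{rec:adams}.

Since $X$ is Borel complete, $F(S^{\infty W},X)=0$. The representation $W$ is inflated from $V$, so isotropy separation now gives $F(S^{\infty W},\Phi^KX)^V=0$. Let $Y$ be the cofiber of the Borel completion map of $\Phi^KX$. By Recollection \ref{rec:segal}(b), $Y$ vanishes over the proper subgroups of $V$. Hence $Y^V=F(S^{\infty W},Y)^V=0$. So $\Phi^KX$ is Borel complete, which gives the claim.
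\end{proof}

\begin{theorem}\label{thm:detection}
An object $M\in\catB(G)$ is genuine if and only if it is genuine over every cyclic $p$-subgroup of $G$.
\end{theorem}
\begin{proof}
Restriction preserves genuine objects. For the converse, induction allows us to assume that $G=P$ is a non-cyclic $p$-group and that $M$ is genuine over every proper subgroup. By Proposition \ref{prop:elab}, we may assume that the Frattini subgroup $K$ is nontrivial.

The group $V=P/K$ has rank at least $2$, and $\Phi^KM\in\catB(V)$ is genuine over the proper subgroups of $V$. So $\Phi^KM$ is genuine. By Lemma \ref{lem:frattini}, $\Phi^PM$ is a finite $\bbS$-module. If it is nonzero, choose a homotopy class of lowest degree with nonzero Hurewicz image modulo $p$, and represent it by a map $S^{j-nW}\to M$. Passing to the cofiber lowers the dimension of $H_*(\Phi^PM;\bbF_p)$. So we may assume that $\Phi^PM=0$.

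Lemma \ref{lem:frattini} also applies to $M^*\otimes M$. With Recollection \ref{rec:segal}(b), it gives
\[
\Phi^P(M^*\otimes M)\simeq(\Phi^PM)^*\otimes\Phi^PM=0.
\]
Hence some $a^n$ is zero on $M$, and $M$ is genuine by Lemma \ref{lem:euler}.
\end{proof}

\section{Cyclic extensions of perfect objects}\label{sec:cyclic}

\begin{proposition}\label{prop:cells}
Let $H\trianglelefteq\Gamma$ with $\Gamma/H$ a cyclic $p$-group. Every $H$-perfect $X\in\catB(\Gamma)$ lies in the thick subcategory generated by the \emph{cells} $\Ind_\Delta^\Gamma L(d)$, where $\Delta$ is a $p$-subgroup with $\Delta\cap H=1$.
\end{proposition}
\begin{proof}
By Recollection \ref{rec:basic}, we may assume that $\Gamma$ is a $p$-group and $k=\bbF_p$. We induct on $|\Gamma/H|$, the case $\Gamma=H$ being clear.

Let $\lambda$ be a faithful character of $\Gamma/H$. Let $Z$ run over representatives of the conjugacy classes of subgroups of order $p$ not contained in $H$, and let $\gamma$ run over representatives of $\bbZ_p/\bbZ$. Put $N_Z=N_\Gamma(Z)$ and
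\[
\Phi_{Z,\gamma}X=\big(J(\gamma(\lambda-1))\otimes X\big)^{tZ}\in\catB(N_Z/Z).
\]
By Proposition \ref{prop:orderp}, almost all of these vanish. If all vanish, then $X$ is $\Gamma$-perfect, by Lemma \ref{lem:perfect}.

We claim that $\Phi_{Z,\gamma}X$ is perfect over $H\cap N_Z$. By Lemma \ref{lem:perfect}, it suffices to consider a subgroup $Z'\leq H\cap N_Z$ of order $p$. Let $V=Z\times Z'$, and let $X'$ be the restriction of $J(\gamma(\lambda-1))\otimes X$ to $V$. As $X'$ is $Z'$-perfect, the support of $\sfH(X'^*\otimes X')$ is proper. By Lemmas \ref{lem:negligible}(b) and \ref{lem:cell}(b), $X'$ lies in the thick subcategory generated by objects induced from proper subgroups of $V$. Applying $(-)^{tZ}$ to such an object gives either zero or a finite module induced from the trivial subgroup of $V/Z$. This proves the claim. By induction, $\Phi_{Z,\gamma}X$ lies in the thick subcategory generated by the cells for $N_Z/Z$.

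Now pass to the idempotent completion of the Verdier quotient by the $\Gamma$-perfect objects. Its mapping spectra are $(X^*\otimes Y)^{t\Gamma}$; see \cite[\S I.3]{NS18}. If $1\neq\Delta$ meets $H$ trivially, then the Euler map of $\lambda|_\Delta$ has $\Delta$-perfect cofiber. So in the quotient, every nonzero cell is a shift of some
\[
F=\Ind_\Delta^\Gamma\big(J(-\gamma(\lambda-1))\otimes L'\big),
\]
where $Z\leq\Delta$ and $L'$ is inflated from a $p$-adic sphere for $\Delta/Z$.

The Mackey formula and Proposition \ref{prop:orderp}(a) show that $\Phi_{Z,\gamma}F=\Ind_{\Delta/Z}^{N_Z/Z}L'$, and that the other functors $\Phi_{Z',\gamma'}$ vanish on $F$. Every cell for $N_Z/Z$ arises in this way. By Recollection \ref{rec:NS}, the mapping spectrum from $F$ to $X$ in the quotient is
\[
\big(L'^{-1}\otimes\Phi_{Z,\gamma}X\big)^{h\Delta/Z}=\Map(\Phi_{Z,\gamma}F,\Phi_{Z,\gamma}X).
\]

Thus the functor $\Phi=(\Phi_{Z,\gamma})$ is fully faithful on maps out of the thick subcategory generated by the cells. The image of this subcategory is thick, so it contains $\Phi X$. We obtain an object $F'$ of that subcategory and a map $F'\to X$ which $\Phi$ inverts. Since $\Phi$ is conservative on the quotient, this map is an equivalence. The $\Gamma$-perfect objects are generated by the cell with $\Delta=1$, so we are done.
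\end{proof}

\begin{construction}\label{cons:types}
Let $Q$ be a cyclic $p$-group and $H$ any group. Invert $a\colon S^0\to S^{W_Q}$ in the category of $H$-perfect objects of $\catB(Q\times H)$, and let $\catQ(Q)$ be the idempotent completion of the result. Its mapping spectra are $\Phi^Q\Hom_H(X,Y)$.

For $\varphi\colon Q\to H$, let $T_\varphi$ be the permutation object on the cosets of the graph of $\varphi$. The cells which survive in $\catQ(Q)$ are the objects $L(d)\otimes T_\varphi$, and they generate by Proposition \ref{prop:cells}.

We have $\Phi^QL(d)=0$ unless $d$ is $\bbZ$-valued. Indeed, let $Z\leq Q$ have order $p$. Then $L(d)^{tZ}$ is zero if $d(Z)\notin\bbZ$, and otherwise it is a shift of the sphere $L(d-d(Z))$ for $Q/Z$. Now use Recollection \ref{rec:NS} and induction.

Since $\Hom_H(T_\varphi,T_{\varphi'})$ is a permutation object, $\catQ(Q)$ is the orthogonal direct sum of subcategories $\catQ(Q)_\theta$. Here $\theta$ runs over the $\bbZ_p/\bbZ$-valued functions on the subgroups of $Q$ with $\theta(1)=0$, and $\catQ(Q)_\theta$ is generated by the $L(d)\otimes T_\varphi$ with $d$ lifting $\theta$. We say that $\theta$ \emph{occurs in $X$ at $Q$} if the $\theta$-component of $X$ is nonzero.
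\end{construction}

\begin{lemma}\label{lem:types}
Let $X\in\catB(Q\times H)$ be $H$-perfect.
\begin{enumerate}
\item If $\theta$ occurs in $X$ at $Q$, then its restriction occurs at each $Q'\leq Q$.
\item If no nonzero $\theta$ occurs in $X$ at any subgroup of $Q$, then $X$ is genuine.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the hypothesis says that $\Phi^QY\neq0$ for some $Y=\Hom_H(L(d)\otimes T_\varphi,X)$ with $d$ lifting $\theta$. By Recollection \ref{rec:NS} and Proposition \ref{prop:orderp}(c), $\Phi^QY$ is obtained from $\Phi^{Q'}Y$ by iterated Tate constructions. So $\Phi^{Q'}Y\neq0$.

For (b), the case $Q=1$ is clear. By induction, $X$ is genuine over $Q'\times H$ for all $Q'<Q$. In $\catQ(Q)$, the identity of $X$ factors through a genuine object. So some $a^n\colon S^{-nW}\otimes X\to X$ factors through a genuine object, and Lemma \ref{lem:euler} applies.
\end{proof}

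\section{Morita equivalences of spherical blocks}\label{sec:blocks}

Blocks of $kG$ lift uniquely to $\bbW G=\pi_0\bbS[G]$. Their lifts are central in $\pi_*\bbS[G]$, so they split $\bbS[G]$ as a product of $\bbS$-algebras $\bbS[G]b$.

\begin{recollection}\label{rec:source}
Let $P$ be a defect group of $b$, and let $i\in(kGb)^P$ be a source idempotent. We use two standard facts; see \cite[Chapter 6]{Lin18} and \cite[Part IV]{AKO11}.
\begin{enumerate}
\item The bimodule $kGb$ is a direct summand of $kGi\otimes_{kP}ikG$.
\item For each $Q\leq P$, the idempotent $\Br_Q(i)$ is nonzero and lies in a single block $e_Q$ of $kC_G(Q)$.
\end{enumerate}
For $Q,Q'\leq P$, write $Q\sim Q'$ if the pairs $(Q,e_Q)$ and $(Q',e_{Q'})$ are conjugate in $G$. Subgroups conjugate in $P$ are equivalent, because $i$ is fixed by $P$.

The bimodule $ikGi$ has a basis $\Omega$ stable under $P\times P$. Its stabilizers are graphs of injections $\varphi\colon R\to P$. For these, $Q\sim\varphi(Q)$ for all $Q\leq R$. Indeed, the Brauer construction of $ikGi$ at the graph of $\varphi|_Q$ is nonzero. It is spanned by elements $\Br_{\varphi(Q)}(i)\,g\,\Br_Q(i)$ with $g$ inducing $\varphi|_Q$, and one of these is nonzero only if ${}^ge_Q=e_{\varphi(Q)}$.
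\end{recollection}

\begin{theorem}\label{thm:main}
Let $b$ and $c$ be blocks of $kG$ and $kH$. A complex of $(kGb,kHc)$-bimodules is isomorphic in the derived category to a splendid Rickard complex if and only if it is the reduction of an invertible $(\bbS[G]b,\bbS[H]c)$-bimodule.
\end{theorem}
\begin{proof}
Let $C$ be a splendid Rickard complex. Then $\Hom_{kH}(C,C)\simeq kGb$, so Theorem \ref{thm:lifting} gives $M$ with $\ol M\simeq C$. By Recollection \ref{rec:basic}, $M$ belongs to the blocks $b$ and $c$ and is perfect on each side. The action maps
\[
\bbS[G]b\to\Hom_H(M,M),\qquad(\bbS[H]c)^{\mathrm{op}}\to\Hom_G(M,M)
\]
are equivalences, because their reductions are. So $M$ is invertible.

Conversely, let $M$ be invertible. It is perfect on each side, so $M\in\catB(G\times H)$. Choose $P$ and $i$ as in Recollection \ref{rec:source}, and lift $i$ to an idempotent of $\pi_0(\bbS[G]b)^{hP}$. It cuts out a summand $iM\in\catB(P\times H)$ of $M$.

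\emph{Step 1: the $p$-adic dimensions.} Let $Q\leq G$ be a cyclic $p$-subgroup. The endomorphism ring of $M$ in $\catQ(Q)$ is
\[
\pi_0\Phi^Q\Hom_H(M,M)=\pi_0\Phi^Q(\bbS[G]b).
\]
This is the direct factor of $\bbW C_G(Q)$ lifting $kC_G(Q)\Br_Q(b)$. The orthogonal decomposition of Construction \ref{cons:types} gives central idempotents in this ring. So each of its blocks $e$ belongs to a single component, which we call $\theta(Q,e)$. Since $G$ acts on $M$, this assignment is compatible with conjugation in $G$.

Now let $Q\leq P$. In $\catQ(Q)$, the summand $iM$ is cut out by a lift of $\Br_Q(i)$, which is nonzero and lies in the block $e_Q$. Hence exactly one function occurs in $iM$ at $Q$, namely $\theta(Q,e_Q)$. Let $\mu(Q)\in\bbZ_p/\bbZ$ be its value at $Q$. By Lemma \ref{lem:types}(a), $\theta(Q,e_Q)$ is the restriction of $\mu$ to the subgroups of $Q$. Moreover, $\mu(Q)=\mu(Q')$ whenever $Q\sim Q'$.

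\emph{Step 2: untwisting over $P$.} As $\bbZ$ is dense in $\bbZ_p$, we may lift $\mu$ to a function $d$ on the cyclic subgroups of $P$ with values in $|P|\bbZ_p$, constant on equivalence classes, with $d(1)=0$. Define a class function on $P$ by
\[
\chi(1)=0,\qquad\chi(u)=\frac{p\,d(\langle u\rangle)-d(\langle u^p\rangle)}{p-1}\quad(u\neq1).
\]
Its values lie in $|P|\bbZ_p$ and depend only on $\langle u\rangle$. So its inner products with the irreducible characters lie in $\bbZ_p$, and $\chi\in\bbZ_p\otimes\tilde R(P)$. Averaging over a cyclic subgroup $Q$ gives $d_\chi(Q)=d(Q)$.

Put $L=J(\chi)$. No nonzero function occurs in $L^{-1}\otimes iM$ at any cyclic subgroup of $P$. By Lemma \ref{lem:types}(b), this object is genuine over $Q\times H$ for every cyclic $Q\leq P$. Each cyclic $p$-subgroup of $P\times H$ lies in such a product. So Theorem \ref{thm:detection} gives
\[
L^{-1}\otimes iM\in\catG(P\times H).
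\]
For later use, let $\varphi\colon R\to P$ have as its graph a stabilizer in $\Omega$. Then $\chi\circ\varphi=\chi|_R$, and therefore $\varphi^*L\simeq L|_R$.

\emph{Step 3: returning to $G$.} Consider the $(G,G)$-bimodule
\[
U=\bbS[G]i\otimes_{\bbS[P]}\big(L^{-1}\otimes i\bbS[G]\big).
\]
Then $U\otimes_{\bbS[G]}M$ is a summand of $\Ind_{P\times H}^{G\times H}(L^{-1}\otimes iM)$, so it is genuine. Since $\ol L\simeq k$, we have $\ol U\simeq kGi\otimes_{kP}ikG$.

We claim that every endomorphism of $\ol U$ lifts to $U$. By adjunction, the endomorphism spectrum of $U$ is $(L\otimes iUi)^{hP}$, where $P$ acts diagonally on the two sides. Construction \ref{cons:weight} gives $i\bbS[G]i\simeq\bbS[\Omega]$, so
\[
iUi\simeq\bbS[\Omega]\otimes_{\bbS[P]}(L^{-1}\otimes\bbS[\Omega]).
\]
Decompose $\Omega\times\Omega$ into orbits. With its diagonal action, $iUi$ becomes a sum of objects $\Ind_R^P(\varphi^*L^{-1})$, where the graph of $\varphi\colon R\to P$ or its transpose fixes a point of $\Omega$. By Step 2, $L\otimes iUi$ is then a sum of objects $\bbS[P/R]$. Recollection \ref{rec:segal}(a) proves the claim. It also shows that $\pi_0\End(U)$ is finite over $\bbZ_p$, so that idempotents lift.

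By Recollection \ref{rec:source}(a), $U$ therefore has a summand $U'$ with $\ol{U'}\simeq kGb$. Put $M'=U'\otimes_{\bbS[G]}M$. Then $M'$ is genuine and $\ol{M'}\simeq\ol M$. As in the first paragraph of the proof, $M'$ is an invertible bimodule. Its inverse is its dual $M'^*$.

\emph{Step 4: the weight complex.} Let $R$ be a $p$-subgroup of $G\times H$ whose intersection $R_0$ with one of the two factors is nontrivial. Then $M'$ is $R_0$-perfect, so $\Phi^{R_0}M'=0$. As $R_0\trianglelefteq R$ and $M'$ is genuine, Recollection \ref{rec:segal}(b) gives $\Phi^RM'=0$.

Over a Sylow subgroup, $\beta M'$ is thus a compact $\beta\bbS$-module whose geometric fixed points vanish outside the family of twisted diagonal subgroups. Hence $M'$ lies in the thick subcategory generated by the $\bbS[X]$ with $X$ free on each side. So $C=w(M')$ may be taken to have terms which are projective on each side.

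On these generators, duals and tensor products over $G$ or $H$ commute with reduction. By Construction \ref{cons:weight},
\[
C\otimes_{kH}C^*\simeq w\big(M'\otimes_{\bbS[H]}M'^*\big)\simeq w(\bbS[G]b)=kGb,
\]
and likewise $C^*\otimes_{kG}C\simeq kHc$. These equivalences show that the summands of $C$ outside the blocks $b$ and $c$ have zero endomorphism rings in the homotopy category. Discarding them leaves a splendid Rickard complex, and it is isomorphic to $\ol M$ in the derived category.
\end{proof}

\begin{corollary}\label{cor:blocks}
Assume $k$ is a splitting field for all subgroups of $G$ and $H$. If $\bbS[G]b$ and $\bbS[H]c$ are Morita equivalent over $\bbS$, then $b$ and $c$ have isomorphic defect groups and fusion systems. A block is splendidly Rickard equivalent to its Brauer correspondent if and only if the two are Morita equivalent over $\bbS$.
\end{corollary}
\begin{proof}
Splendid Rickard equivalences preserve defect groups and fusion systems, by \cite{Pui99}; see also \cite{BP20}. Both claims now follow from Theorem \ref{thm:main}.
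\end{proof}

\subsection*{Open questions}
\begin{enumerate}
\item How much of the sphere does Theorem A need? For fixed $G$ and $H$, does it remain true over a sufficiently high Postnikov truncation of $\bbS$, or over a chromatic localization of large height?
\item Construction \ref{cons:spheres} produces autoequivalences of $\bbS[G]b$ whose reduction is the identity. What is the full kernel of the map from the derived Picard group of $\bbS[G]b$ to that of $kGb$?
\item Proposition \ref{prop:cells} shows that for a cyclic group, $\catB(G)$ is generated by objects induced from invertible ones. Is this true for an elementary abelian group of rank two?
\end{enumerate}

\begin{thebibliography}{AGM85}

\bibitem[AGM85]{AGM85} J.~F. Adams, J.~H. Gunawardena and H.~Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology 24 (1985), 435--460.

\bibitem[AKO11]{AKO11} M.~Aschbacher, R.~Kessar and B.~Oliver, \emph{Fusion systems in algebra and topology}, Cambridge University Press, 2011.

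\bibitem[Bon10]{Bon10} M.~V. Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010), 387--504.

\bibitem[BP20]{BP20} R.~Boltje and P.~Perepelitsky, \emph{$p$-permutation equivalences between blocks of group algebras}, arXiv:2007.09253.

\bibitem[Bro90]{Bro90} M.~Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque 181--182 (1990), 61--92.

\bibitem[Car84]{Car84} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984), 189--224.

\bibitem[CMP87]{CMP87} J.~Caruso, J.~P. May and S.~B. Priddy, \emph{The Segal conjecture for elementary abelian $p$-groups, II}, Topology 26 (1987), 413--433.

\bibitem[DW88]{DW88} W.~G. Dwyer and C.~W. Wilkerson, \emph{Smith theory revisited}, Ann. of Math. 127 (1988), 191--198.

\bibitem[FTY]{FTY} T.~Feng, D.~Treumann and A.~Yuan, preprint on Brou\'e's conjecture over ring spectra. Quoted from memory; none of its results is used here.

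\bibitem[Gie75]{Gie75} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa 2 (1975), 1--31.

\bibitem[GM26]{GM26} J.~O. G\'omez and S.~K. Miller, \emph{The classification of integral endotrivial complexes}, arXiv preprint, 2026.

\bibitem[Kat70]{Kat70} N.~M. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem[Lin18]{Lin18} M.~Linckelmann, \emph{The block theory of finite group algebras}, Vol.~II, Cambridge University Press, 2018.

\bibitem[LNR12]{LNR12} S.~Lun{\o}e-Nielsen and J.~Rognes, \emph{The topological Singer construction}, Doc. Math. 17 (2012), 861--909.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[SAG]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Mil24]{Mil24} S.~K. Miller, \emph{Endotrivial complexes}, J. Algebra 650 (2024), 173--218.

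\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem[OY18]{OY18} C.~Okay and E.~Yal\c{c}{\i}n, \emph{Dimension functions for spherical fibrations}, Algebr. Geom. Topol. 18 (2018), 3907--3941.

\bibitem[Pui99]{Pui99} L.~Puig, \emph{On the local structure of Morita and Rickard equivalences between Brauer blocks}, Progress in Mathematics 178, Birkh\"auser, 1999.

\bibitem[Ric96]{Ric96} J.~Rickard, \emph{Splendid equivalences: derived categories and permutation modules}, Proc. London Math. Soc. 72 (1996), 331--358.

\bibitem[RS87]{RS87} K.~Roggenkamp and L.~Scott, \emph{Isomorphisms of $p$-adic group rings}, Ann. of Math. 126 (1987), 593--647.

\bibitem[Ser65]{Ser65} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965), 413--420.

\bibitem[Sos19]{Sos19} V.~Sosnilo, \emph{Theorem of the heart in negative $K$-theory for weight structures}, Doc. Math. 24 (2019), 2137--2158.

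\bibitem[Tre15]{Tre15} D.~Treumann, \emph{Representations of finite groups on modules over $K$-theory}, with an appendix by A.~Mathew, arXiv preprint, 2015.

\bibitem[Wei88]{Wei88} A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. 127 (1988), 317--332.

\end{thebibliography}
\end{document}
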